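# Stripes are the ground states of the Swift–Hohenberg and Ohta–Kawasaki energies near onset, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that exactly periodic stripes are the global minimizers of a general class of rotation-invariant phase-field energies near the onset of pattern formation. The result holds in every dimension, with a parameter range independent of the size of the domain. It covers the Swift–Hohenberg, phase-field crystal and diffuse-interface Ohta–Kawasaki energies, including slightly asymmetric compositions. The identity behind the proof also gives optimality of lamellae for the symmetric sharp-interface Ohta–Kawasaki energy in all dimensions, which was known for $d\le7$. As an application we construct asymmetric grain boundaries for the Swift–Hohenberg equation.

## 1. Introduction

### 1.1 The problem and previous results

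Do stripes minimize the standard isotropic pattern-forming energies among all multidimensional competitors? Peletier and Veneroni [PV] ask this question, citing the Swift–Hohenberg and block copolymer models. Formal asymptotics and numerics predict a positive answer near the order–disorder transition [CMW]. The following has been proved.

- In one dimension, minimizers are periodic for several models [Mü, GLL].
- In higher dimensions there are results on uniform energy distribution [ACO, Sp], stripes in thin domains [MS], and optimality of the constant state [IZ].
- Exact stripes are known for anisotropic models [GS, DR1], including a diffuse-interface one [DKR].
- Daneri and Runa [DR2] obtained stripes for isotropic sharp-interface energies with kernels decaying like $|x|^{-p}$, $p\ge d+3$, near criticality.
- Reggiani [Re] proved optimality of lamellae for the sharp-interface Ohta–Kawasaki and Yukawa energies at symmetric composition for $2\le d\le7$, leaving $d\ge8$ open.

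The last two results concern two-valued functions. To my knowledge, the question for rotation-invariant phase-field energies on large domains was open in every dimension $d\ge2$.

### 1.2 New results

Let $\mathbb T$ be any flat $d$-dimensional torus. Functions on $\mathbb T$ are real and are identified with their periodic lifts. We write $\langle\cdot\rangle$ for the mean over $\mathbb T$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the corresponding $L^2$ product and norm. Consider

$$E(u)=\frac1{2\delta}\sum_\xi m(|\xi|^2)|\hat u(\xi)|^2+\langle W(u)\rangle ,\qquad u=\sum_\xi\hat u(\xi)e^{i\xi\cdot x}.$$

The symbol $m:[0,\infty)\to[0,\infty]$ is finite on $(0,\infty)$ and satisfies:

- $m$ is $C^2$ near $1$, with $m(1)=m'(1)=0<m''(1)$;
- $\inf_{|s-1|\ge\sigma}m(s)>0$ for every $\sigma>0$;
- $\ell:=1/m$ is $C^2$ on $[2,\infty)$, with $\ell'$ and $\ell''$ bounded there.

The value $m(0)=\infty$ encodes the constraint $\langle u\rangle=0$. Put $W_0(s)=s^4/4-s^2/2$.

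**Theorem A.** Given $d$ and $m$, there are an integer $K$ and $\eta>0$ with the following property. Let $0<\delta\le\eta$, and let $W$ be a Borel function with

$$\|W-W_0\|_{C^K[-3,3]}\le\eta,\qquad W(s)\ge W_0(s)-\eta s^4\quad(|s|>3).$$

Then there are $k>0$, $e_*\in\mathbb R$ and an even function $U$ of least period $2\pi$ such that, with

$$\mathcal S=\{U(k\nu\cdot x+\varphi):|\nu|=1,\ \varphi\in\mathbb R\},\qquad \operatorname{dist}_R(u,x)=\min_{s\in\mathcal S}\|u-s\|_{L^2(B_R(x))},$$

we have, for every torus $\mathbb T$, every $u\in L^2(\mathbb T)$ and every $R>0$,

$$E(u)-e_*\ \ge\ c_R\,\big\langle \operatorname{dist}_R(u,\cdot)^2+u^4\mathbf 1_{|u|>2}\big\rangle. \tag{1}$$

Here $c_R>0$ depends only on $R,d,m$. Moreover, $E(u)=e_*$ if and only if $u\in\mathcal S$.

Thus, on every torus whose frequency lattice contains a vector of length $k$, the minimizers are exactly the stripes in $\mathcal S$ that fit on it. For dilates of an arbitrary torus, $\inf E\to e_*$ as the volume tends to infinity: truncate the Fourier series of $U$ and adjust the wave vector slightly.

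**Corollary.** There is $c=c(d)>0$ such that Theorem A applies, after rescaling, to the following energies.

(a) The Swift–Hohenberg (Landau–Brazovskii) energy
$$\big\langle \tfrac12|(1+\Delta)z|^2-\tfrac\mu2z^2+\gamma z^3+\tfrac14z^4\big\rangle,\qquad 0<\mu\le c,\quad \gamma^2\le c\mu,$$
with or without the phase-field crystal constraint $\langle z\rangle=0$.

(b) The Ohta–Kawasaki energy with prescribed mean $\bar z$,
$$\big\langle \tfrac{\varepsilon^2}2|\nabla z|^2+\tfrac14(1-z^2)^2+\tfrac12|\nabla\Delta^{-1}(z-\bar z)|^2\big\rangle,\qquad 0<1-2\varepsilon\le c,\quad \bar z^2\le c(1-2\varepsilon).$$

*Proof.* In (a), take $z=\sqrt\mu\,u$, $\delta=\mu$, $m(s)=(s-1)^2$ and $W=W_0+\gamma\mu^{-1/2}s^3$. In the constrained case set $m(0)=\infty$. In (b), put $\mu=1-2\varepsilon-3\bar z^2$ and $z=\bar z+\sqrt\mu\,u(x/\sqrt\varepsilon)$. Then $\delta=\mu/\varepsilon$, $m(s)=(s-1)^2/s$ and $W=W_0+\bar z\mu^{-1/2}s^3$. ∎

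The region in (b) has the parabolic shape predicted in [CMW]. I do not determine the optimal $c$, or treat diffuse interfaces far from onset.

**Theorem B.** Let $d\ge1$, let $u\in BV(\mathbb T;\{\pm1\})$ have mean zero, and let $\Delta\psi=u$. Then
$$\frac{|Du|(\mathbb T)}{|\mathbb T|}+\frac32\langle|\nabla\psi|^2\rangle\ge\frac32 ,$$
with equality if and only if $u=\operatorname{sign}\cos(\frac\pi2\nu\cdot x+\varphi)$ for some unit vector $\nu$ and some $\varphi$.

All other positive coefficients follow by scaling. This removes the restriction $d\le7$ from the unscreened case of [Re].

**Theorem C.** Let $d=2$, $m(s)=(s-1)^2$, $W=W_0$ and $0<\delta\le\eta$. For every $\alpha\in(\pi/6,\pi/2]$ the equation
$$(1+\Delta)^2u=\delta(u-u^3)$$
has a bounded smooth solution $u(x,y)$, of period $2\pi/(k\sin\alpha)$ in $y$, with the following property. Its local $L^2$ distance to the set of translates of $U(kx)$ tends to $0$ as $x\to-\infty$. Its local $L^2$ distance to the set of translates of $U(k(x\cos\alpha+y\sin\alpha))$ tends to $0$ as $x\to+\infty$.

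Symmetric walls were constructed in [HS, SW], and orthogonal walls in convection in [BHI, Io]. Asymmetric walls were studied numerically in [LS]. I know of no earlier existence proof for oblique asymmetric walls in this equation.

### 1.3 Method

The starting point is the variational argument of Buffoni, Haragus and Iooss [BHI]. They reduce convection near onset to the amplitudes $\alpha_1,\alpha_2$ of two orthogonal rolls. The reduced energy consists of squared derivatives plus

$$\tfrac14(\alpha_1^2+\alpha_2^2-1)^2+\tfrac12(g-1)\alpha_1^2\alpha_2^2. \tag{2}$$

This sum of squares controls the distance to a pure roll, and a concentration argument then produces a wall.

Lemma 2 is a coordinate-free version of (2), valid for arbitrarily many rolls in arbitrary directions. Lemma 4 shows that the same squares absorb all corrections to the amplitude approximation, which makes the result exact. Section 7 applies the concentration argument of [BHI] to the full equation. I also use three classical devices: Bochner-type identities, a $P$-function, and calibrations.

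## 2. An identity, and the proof of Theorem B

For a smooth function $v$, set

$$p=\nabla v,\quad A=\nabla^2v,\quad \tau=\Delta v,\quad N_{ijl}=p_iA_{jl}-p_jA_{il},\quad Z=\tau p-Ap .$$

Then $Z_j=\sum_iN_{jii}$, $\operatorname{div}Z=\tau^2-|A|^2$ and $\frac12|N|^2=|p|^2|A|^2-|Ap|^2$. Substituting $Ap=\tau p-Z$ gives

$$|p|^2\operatorname{div}Z=2\tau\,p\cdot Z-|Z|^2-\tfrac12|N|^2,\qquad Ap\cdot Z=\tau\,p\cdot Z-|Z|^2 .$$

Hence, for a weight $\omega=\omega(r)$ with $r=|p|$,

$$r^2\operatorname{div}(\omega Z)=(2\omega+r\omega')\,\tau\,p\cdot Z-(\omega+r\omega')|Z|^2-\tfrac\omega2|N|^2. \tag{3}$$

Take $\omega=r^2$, cancel $r^2$ and average:

$$8\langle\tau\,p\cdot Z\rangle=\|N\|^2+6\|Z\|^2. \tag{4}$$

**Proof of Theorem B.** Use this notation with $v=\psi\in C^1\cap H^2$, so that $\tau=u$. Define

$$(\omega,V)=\Big(\frac{r^2}4,\ \frac{3-r^2}2\,p\Big)\ \text{ for } r\le1,\qquad (\omega,V)=\Big(\frac1r-\frac3{4r^2},\ \frac pr\Big)\ \text{ for } r\ge1 .$$

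Both are $C^1$ functions of $p$, and $|V|\le1$. Direct differentiation gives

$$\operatorname{div}V=\tfrac32(1-r^2)_+\,\tau+\min(1,r^{-3})\,p\cdot Z .$$

For smooth functions, (3) gives

$$\langle\min(1,r^{-3})\,\tau\,p\cdot Z\rangle=\Big\langle\tfrac34\min(1,r^{-4})|Z|^2+\frac{\omega}{2r^2}|N|^2\Big\rangle .$$

Both integrands are quadratic in $A$ with coefficients continuous in $p$, so the identity holds for $\psi$ by mollification. Since $u^2=1$,

$$\frac{|Du|(\mathbb T)}{|\mathbb T|}\ge\langle u\operatorname{div}V\rangle\ge\tfrac32\langle(1-r^2)_+\rangle+\Big\langle\frac{\omega}{2r^2}|N|^2\Big\rangle\ge\tfrac32-\tfrac32\langle r^2\rangle .$$

This is the inequality.

Equality forces $r\le1$ everywhere, $N=0$ a.e., and $r=1$ on $\operatorname{supp}Du$. Since $N=0$, the field $p/r$ equals a constant $\nu$ on each component of $\{r>0\}\subset\mathbb R^d$. Because $p$ is a gradient, $r$ is locally a function of $\nu\cdot x$ there. By continuity, the component contains every hyperplane orthogonal to $\nu$ that it meets. Distinct components are disjoint, so they are parallel, and $\psi$ depends on one variable.

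Now $|\psi'|\le1$, and $\psi''=\pm1$ can jump only where $|\psi'|=1$. So $u$ consists of layers of width $2$. Conversely, such layers have energy $1+\frac32\cdot\frac13=\frac32$. ∎

## 3. The stripe profile

In Sections 3–6, constants $c,C>0$ depend only on $d,m,K$ unless stated otherwise. Constants $C$ that appear as exponents are independent of $K$. We fix $K$ so large that all series below converge, and then take $\eta$ small. Put $a_*=2/\sqrt3$.

**Lemma 1.** There are $k$ and $U(\phi)=\sum_{n\ge0}a_n\cos n\phi$ with the following properties. Write $a=a_1$ and $-W'(U)=\sum g_n\cos n\phi$. Then $|a-a_*|\le\eta^{1/2}$, $|k^2-1|\le\delta$, $|U|<2$, $|g_n|\le C(1+n)^{2-K}$, and

$$a_n=\delta\ell(n^2k^2)g_n\ \ (n\ne1),\qquad \delta g_1=m(k^2)a,\qquad m'(k^2)a^2=\delta^2\sum_{n\ge2}n^2\ell'(n^2k^2)g_n^2. \tag{5}$$

*Proof.* Consider triples $(a,\lambda,z)$ with $|a-a_*|\le\eta^{1/2}$ and $|\lambda-1|\le\delta$, where $z$ is even, $2\pi$-periodic, has no first harmonic, and $\|z\|_{H^{K-2}}\le\eta^{3/4}$. They form a compact convex subset of $\mathbb R^2\times H^1$.

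For $U=a\cos\phi+z$ we have $\|W'(U)\|_{H^{K-2}}\le C$ and $g_1=a-\frac34a^3+O(\eta^{3/4})$. Using the local inverse of $m'$ near $1$, define a continuous map by

$$a^+=a+\tfrac12\big(g_1-m(\lambda)a/\delta\big),\qquad z^+=\delta\sum_{n\ne1}\ell(n^2\lambda)g_n\cos n\phi,$$
$$m'(\lambda^+)=\delta^2a^{-2}\sum_{n\ge2}n^2\ell'(n^2\lambda)g_n^2 .$$

Then $\|z^+\|_{H^{K-2}}=O(\delta)$ and $\lambda^+-1=O(\delta^2)$. The map $a\mapsto a+\frac12(a-\frac34a^3)$ fixes $a_*$ and has derivative zero there, so $a^+-a_*=O(\eta^{3/4})$. Schauder's theorem gives a fixed point. Set $k^2=\lambda$. ∎

Let $e_*$ be the energy of $U(kx_1)$, which is finite by (5). Every element of $\mathcal S$ has this energy on every torus on which it is defined.

Until the end of Section 6 we rescale space so that $k=1$, replacing $m(s)$ by $m(k^2s)$. Then (5) holds with $k=1$, and

$$\beta:=m(1)/\delta\in[0,C\delta],\qquad \beta':=m'(1)/\delta=O(\delta).$$

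There is a fixed interval $I=[1-\sigma,1+\sigma]$, with $\sigma\le\frac14$, such that

$$m(s)\ge m(1)+m'(1)(s-1)+c(s-1)^2\ \text{ on }I,\qquad m\ge c\ \text{ off }I. \tag{6}$$

Put $L=-\Delta$. Let $\ell_\perp$ equal $\ell$ off $I$ and $0$ on $I$. It is bounded, and has two bounded derivatives on $[3,\infty)$.

## 4. Functions with frequencies near the critical sphere

Fix $\chi\in C_c^\infty(\frac12,\frac32)$ with $0\le\chi\le1$ and $\chi=1$ on $I$. The kernel of $\chi(L)$ is integrable on $\mathbb R^d$. So $\chi(L)$ has norm at most some $C_0\ge2$ on $L^\infty$ of every torus.

Given $M\ge1$, call $v$ *admissible* if its frequencies satisfy $|\xi|^2\in[\frac12,\frac32]$ and $\|v\|_\infty\le C_0M$. In addition to the notation of Section 2, put

$$h=\Delta v+v,\qquad P=|p|^2+v^2-a^2,$$
$$\mathcal D=\|P\|^2+\|N\|^2+M^2\|h\|^2,\qquad X=\langle v^2\rangle-\tfrac12a^2,\qquad H=\langle vh\rangle .$$

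Each derivative of $v$ is $O(M)$ by Bernstein's inequality. The frequencies of $h,P,N$ lie in $|\xi|\le3$, so their derivatives are controlled in $L^2$ by the functions themselves. We have

$$Z=hp-\tfrac12\nabla P,\qquad \langle P\rangle=2X-H,\qquad (|v|-a)_+\le(v^2-a^2)_+\le|P|, \tag{7}$$

$$\Delta f(v)=f'(v)h+f''(v)P+(a^2-v^2)f''(v)-vf'(v). \tag{8}$$

### 4.1 The sum of squares

**Lemma 2.** Let $\mathcal Q=\frac38\|P\|^2+\frac3{32}\|N\|^2+\frac9{16}\|Z\|^2$. For admissible $v$,

$$\langle v^4\rangle=\tfrac38a^4+\tfrac32a^2X+\mathcal Q+O(M\|h\|\sqrt{\mathcal D}).$$

For $v=a(\alpha_1\cos x_1+\alpha_2\cos x_2)$, the quantity $\mathcal Q$ equals $\frac32a^4$ times (2) with $g=2$.

*Proof.* Write $\approx$ for equality up to the stated error. By (8),
$$(\Delta+9)(v^3-\tfrac34a^2v)=(3v^2-\tfrac34a^2)h+6vP,$$
which has norm $O(M\sqrt{\mathcal D})$. Pairing with $(\Delta+9)^{-1}h$ gives $\langle v^3h\rangle\approx\frac34a^2H$. Consequently $\langle vh|p|^2\rangle\approx\frac14a^2H$. Since $3\langle v^2|p|^2\rangle=\langle v^4\rangle-\langle v^3h\rangle$,

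$$\langle v^2P\rangle\approx\tfrac43\langle v^4\rangle-\tfrac14a^2H-a^2X-\tfrac12a^4 .$$

Using (7) and $\operatorname{div}(vp)=P+a^2-2v^2+vh$, we get

$$\begin{aligned}\langle\tau\,p\cdot Z\rangle&\approx-\langle v\,p\cdot Z\rangle=-\langle vh|p|^2\rangle-\tfrac12\langle P\operatorname{div}(vp)\rangle\\&\approx-\tfrac14a^2H-\tfrac12\|P\|^2-\tfrac12a^2(2X-H)+\langle v^2P\rangle\\&\approx\tfrac43\langle v^4\rangle-2a^2X-\tfrac12a^4-\tfrac12\|P\|^2 .\end{aligned}$$

Now apply (4). ∎

### 4.2 The transverse Laplacian

Put
$$Q=p\otimes p-vA,\qquad T=a^2\mathrm{Id}-Q,\qquad \theta=\operatorname{tr}(TAT).$$
For $v=a\cos(\nu\cdot x)$ we have $Q=a^2\nu\otimes\nu$. So $\theta/a^4$ plays the role of the Laplacian of $v$ along the stripes.

Differentiation gives $\partial_lQ_{ij}-\partial_iQ_{lj}=2N_{ilj}$ and $\operatorname{div}Q=hp-v\nabla h$. By Parseval's identity,
$$\|\nabla Q\|^2=2\|N\|^2+\|hp-v\nabla h\|^2\le C\mathcal D .$$

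In the ring of polynomials in $a$, $v$ and the derivatives of $v$, let $\mathcal I$ be the ideal generated by the components of $h,P,N,\nabla Q$ and all their derivatives. It is closed under differentiation. Each fixed element of $\mathcal I$ has $L^2$ norm at most $CM^C\sqrt{\mathcal D}$. Each fixed element of $\mathcal I^2$ has $L^1$ norm at most $CM^C\mathcal D$. Write $\equiv$ for equality modulo $\mathcal I^2$.

**Lemma 3.** The entries of $Tp$, $TA$ and $T\partial_lA$ belong to $\mathcal I$, and so does $\theta$. Moreover,

$$(\Delta+1)\theta\equiv\operatorname{tr}(T^2\nabla^2h),\qquad (a^2-v^2)\theta\equiv a^4\,p\cdot Z. \tag{9}$$

*Proof.* We have $Tp=(vh-P)p-vZ\in\mathcal I$ and $\nabla T\in\mathcal I$. Differentiating $Tp$ once and twice proves the first assertion.

Expand $(\Delta+1)\operatorname{tr}(TAT)$. A term in which both factors $T$ are differentiated lies in $\mathcal I^2$. So does a term in which just one is differentiated, because the other multiplies $A$ or $\partial_lA$. Since $(\Delta+1)A=\nabla^2h$, the first relation in (9) follows.

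For the second, let $\Xi=|p|^2\mathrm{Id}-p\otimes p$. Then $(\Xi A)_{jl}=\sum_ip_iN_{ijl}\in\mathcal I$, and
$$\Xi Q=-v\,\Xi A,\qquad \operatorname{tr}(\Xi A)=p\cdot Z,\qquad \operatorname{tr}(A\Xi A)=\tfrac12|N|^2\equiv0 .$$
Therefore
$$\begin{aligned}(a^2-v^2)\theta\equiv|p|^2\theta&=\operatorname{tr}(\Xi TAT)+Tp\cdot ATp\\&\equiv a^2\operatorname{tr}(\Xi AT)+v\operatorname{tr}(\Xi A\,AT)\\&\equiv a^4\,p\cdot Z+a^2v\operatorname{tr}(A\Xi A)\equiv a^4\,p\cdot Z.\qquad∎\end{aligned}$$

### 4.3 Local averages are affine up to the defect

Let $\mathrm{Ch}_n$ be the Chebyshev polynomials, so that $\mathrm{Ch}_n(\cos\phi)=\cos n\phi$. Fix a smooth $\zeta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put

$$t_0=1,\qquad t_n(s)=\mathrm{Ch}_n(s/a)\,\zeta\big(n^2(s^2/a^2-1)\big)\quad(n\ge1).$$

For $s^2/a^2\le1+n^{-2}$ we have $|\mathrm{Ch}_n(s/a)|\le\cosh1$. Markov's inequality for polynomials then gives $\|t_n\|_{C^j(\mathbb R)}\le C_j(1+n)^{2j}$. We often omit the argument $v$ of $t_n$ and its derivatives.

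By (8) and Chebyshev's equation,

$$(\Delta+n^2)\,t_n(v)=t_n'h+t_n''P+\rho_n(v), \tag{10}$$

where $\rho_n$ is smooth and vanishes on $[-a,a]$. By (7),

$$|\rho_n(v)|\le Cn^8\min(|P|,P^2),\qquad \|(\Delta+n^2)\,t_n(v)\|\le Cn^8\sqrt{\mathcal D}. \tag{11}$$

These constants do not depend on $M$.

Let $\mathcal F$ be a functional defined on admissible functions on all tori. Write $[\mathcal F]\le\kappa$ if there are $c_0,c_1,c_2\in[-\kappa,\kappa]$, independent of $v$ and $\mathbb T$, such that

$$|\mathcal F(v)-c_0-c_1X-c_2H|\le\kappa\,\mathcal D .$$

Such bounds add under absolutely convergent sums.

**Lemma 4.** There is an integer $K_0$, independent of $K$, with the following property. For continuous $f$ put $|f|_*=\|f\|_{C^{K_0}[-2,2]}+\sup_{|s|\le C_0M}|f(s)|$. Then, for each $\omega\in\{h,\theta,P,1\}$,
$$[\langle f(v)\,\omega\rangle]\le CM^C|f|_* .$$

*Proof.* For a given $\omega$ it suffices to show that $[\langle t_n\omega\rangle]\le C(M(1+n))^C$ for all $n$. Indeed, expand $f(a\cos\phi)=\sum f_n\cos n\phi$. For large $K_0$, these bounds can be summed against $|f_n|$, and $\sum f_nt_n$ converges in $C^2(\mathbb R)$. The remainder $\tilde f=f-\sum f_nt_n$ vanishes on $[-a,a]$. Hence $|\tilde f(v)|\le C|f|_*\min(|P|,P^2)$, and $|\langle\tilde f(v)\omega\rangle|\le CM^C|f|_*\mathcal D$.

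We treat the four weights in order, increasing $K_0$ at each step. Write $\simeq$ for equality up to $C(M(1+n))^C\mathcal D$.

*Step 1: $\omega=h$.* For $n\ne1$, pair (10) with $(\Delta+n^2)^{-1}h$ and use (11). This gives $\langle t_nh\rangle\simeq0$. Also $\langle t_1h\rangle\simeq H/a$, since $|t_1(v)-v/a|\le C|P|$.

*Step 2: $\omega=\theta$.* By (9), (11) and integration by parts,
$$\begin{aligned}(1-n^2)\langle t_n\theta\rangle&=\langle t_n(\Delta+1)\theta\rangle-\langle\theta(\Delta+n^2)t_n\rangle\\&\simeq\langle t_n\operatorname{tr}(T^2\nabla^2h)\rangle=-\big\langle\nabla h\cdot(t_n'T^2p+t_n\operatorname{div}T^2)\big\rangle\simeq0 .\end{aligned}$$
This settles $n\ne1$. On $[-a,a]$ we have $s(a^2-s^2)=\frac{a^3}4(t_1-t_3)$. So, by (9) and (4),
$$\tfrac{a^3}4\langle(t_1-t_3)\theta\rangle\simeq a^4\langle v\,p\cdot Z\rangle=a^4\langle(h-\tau)\,p\cdot Z\rangle\simeq0 .$$
This settles $n=1$.

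*Step 3: $\omega=P$.* The case $n=0$ is in (7). For $n\ge1$, (11), (7) and (9) give
$$n^2\langle t_nP\rangle\simeq\langle t_n'\,p\cdot\nabla P\rangle=2\langle t_n'(|p|^2h-p\cdot Z)\rangle\simeq2\big\langle (a^2-v^2)\,t_n'(v)\,(h-a^{-4}\theta)\big\rangle .$$
Apply Steps 1 and 2 to the function $(a^2-s^2)t_n'(s)$.

*Step 4: $\omega=1$.* The case $n=0$ is trivial. Averaging (10) gives $n^2\langle t_n\rangle\simeq\langle t_n'h\rangle+\langle t_n''P\rangle$. Apply Steps 1 and 3. ∎

## 5. The reduced energy

Fix $\zeta_1\in C_c^\infty(-3,3)$ with $0\le\zeta_1\le1$ and $\zeta_1=1$ on $[-2,2]$. Put $W_1=W_0+\zeta_1(W-W_0)$. Then

$$W_1''\ge-2,\qquad W(s)\ge W_1(s)-\eta s^4\mathbf 1_{|s|>2}. \tag{12}$$

Define functions on $\mathbb R$ by

$$g=\sum_{n\ne1}g_nt_n,\qquad G=\sum_{n\ne1}a_nt_n,\qquad F(s)=s+G(s),\qquad \Gamma(s)=\beta s+g(s).$$

In $C^{K_0}(\mathbb R)$ we have $g=O(1)$ and $G=O(\delta)$. By (5),

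$$F(a\cos\phi)=U(\phi),\qquad W_1'(F)+\Gamma=0\ \text{ on }[-a,a]. \tag{13}$$

Inside means and $L^2$ norms, $g,G,F,\Gamma$ are evaluated at $v$, and $\ell_\perp g$ means $\ell_\perp(L)(g(v))$. Let $\Pi=\mathbf 1_{[1/2,3/2]}(L)$. For $n\ge2$ we have $|\ell_\perp(s)-\ell(n^2)|\le C|s-n^2|$, while $t_0$ is an exact eigenfunction of $L$. Thus (11) and (5) give

$$\|\Pi g\|\le C\sqrt{\mathcal D},\qquad \|\Pi G\|+\|\delta\ell_\perp g-G\|\le C\delta\sqrt{\mathcal D}. \tag{14}$$

Define the reduced energy

$$\Phi(v)=\big\langle W_1(F)+F\Gamma-\tfrac\beta2v^2-vg\big\rangle-\tfrac{\beta'}2H-\tfrac\delta2\langle g,\ell_\perp g\rangle .$$

**Proposition 5.** If $\eta$ is small and $M\le\log^2(1/\eta)$, every admissible $v$ satisfies
$$\Phi(v)\ge e_*+c\mathcal D-CM^2\|h\|^2 .$$

*Proof.* The first integrand in $\Phi$ is $W_0(v)+f(v)$, where
$$f=W_1(F)-W_0+G\Gamma+\tfrac\beta2s^2,\qquad |f|_*\le C\eta M^3 .$$

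We next show that $[\langle g,\ell_\perp g\rangle]\le CM^C$. Expand both factors in the $t_n$. The terms $\langle t_0,\ell_\perp t_j\rangle=\ell(0)\langle t_j\rangle$ are covered by Lemma 4.

For $n,j\ge2$, let $q$ be the affine interpolant of $\ell$ at $n^2$ and $j^2$, or the tangent if $n=j$. Then
$$|\ell_\perp(s)-q(s)|\le C|s-n^2|\,|s-j^2|\qquad(s\ge0).$$
For $s\ge3$ this follows from the bound on $\ell''$. For $s<3$ it follows from $|q(s)|\le Cn^2$. By (11), replacing $\ell_\perp$ by $q$ in $\langle t_n,\ell_\perp t_j\rangle$ costs at most $Cn^8j^8\mathcal D$. What remains is a combination, with polynomially bounded coefficients, of $\langle t_nt_j\rangle$ and
$$\langle t_n,Lt_j\rangle=\langle t_n't_j'\,(P+a^2-v^2)\rangle .$$
Lemma 4 applies to both. Summing over $n,j$ proves the claim.

Lemmas 2 and 4 now give constants $c_i$, independent of $v$ and $\mathbb T$, such that

$$\Phi(v)=c_0+c_1X+c_2H+\tfrac14\mathcal Q+O(M\|h\|\sqrt{\mathcal D})+O(\eta M^C\mathcal D). \tag{15}$$

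We identify these constants by testing on $v=b\cos(\sqrt\lambda\,x_1)$, with $(b,\lambda)$ near $(a,1)$. Here
$$X=\tfrac12(b^2-a^2),\qquad H=\tfrac12(1-\lambda)b^2,\qquad \mathcal D=O(X^2+H^2).$$

At $(b,\lambda)=(a,1)$ we have $\delta\ell_\perp g=G$, and $g(v)$ and $G(v)$ have no first harmonic. Using (13) and (5), we find at this point

$$\Phi=\langle W(U)\rangle+\tfrac\beta2\|v\|^2+\tfrac12\langle Gg\rangle=e_*,$$
$$\partial_b\Phi=\langle(F\Gamma'-\beta v-g-vg'-Gg')\cos x_1\rangle=\langle(\beta G-g)\cos x_1\rangle=0,$$
$$\partial_\lambda\Phi=\tfrac14\beta'a^2-\tfrac\delta4\sum_{n\ge2}n^2\ell'(n^2)g_n^2=0 .$$

Hence $c_0=e_*$ and $c_1=c_2=0$. Finally, $\mathcal Q\ge c(\mathcal D-M^2\|h\|^2)$, and $\eta M^C\to0$ as $\eta\to0$. Young's inequality in (15) completes the proof. ∎

## 6. Proof of Theorem A

We may assume $E(u)<\infty$, so that $u\in L^4$. Put $Y=\langle u^4\mathbf 1_{|u|>2}\rangle$ and $\Lambda=\log(1/\eta)$.

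**Step 1: truncation.** Pointwise,
$$\int_\Lambda^{\Lambda^2}M^2(|u|-M)_+^2\,\frac{dM}M\le\frac{u^4}{12}\mathbf 1_{|u|>2}.$$
So there is $M\in[\Lambda,\Lambda^2]$ for which $\tilde u=\max(-M,\min(u,M))$ satisfies

$$M^2\|u-\tilde u\|^2\le Y/\log\Lambda. \tag{16}$$

The function $v=\chi(L)\tilde u$ is admissible. Put

$$u_1=\mathbf 1_I(L)u,\qquad u_2=u-u_1,\qquad w=\tilde u-F(v),\qquad Y_1=\langle u^4-\tilde u^4\rangle,$$
$$S=\|(L-1)u_1\|^2+\|u_2-\delta\ell_\perp g\|^2,\qquad \mathcal B=\sqrt S+\delta\sqrt{\mathcal D}+\|u-\tilde u\| .$$

By (14), $\|u_2-G\|+\|\Pi u_2\|\le C\mathcal B$. We also have
$$v-u_1=\chi(L)(u_2+\tilde u-u),\qquad h=-(L-1)v,\qquad w=(u_1-v)+(u_2-G)+(\tilde u-u).$$
Therefore

$$\|\Pi u_2\|+\|v-u_1\|+\|h\|+\|w\|\le C\mathcal B. \tag{17}$$

**Step 2: the quadratic part.** Use (6), and complete the square at frequencies off $I$. The quadratic part of $E(u)$ is at least

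$$\tfrac\beta2\|u_1\|^2+\tfrac{\beta'}2\langle u_1,(L-1)u_1\rangle+\langle u_2g\rangle-\tfrac\delta2\langle g,\ell_\perp g\rangle+\frac c\delta S .$$

If $m(0)=\infty$, the zero frequency contributes nothing to either side. Since $v-u_1=\Pi(v-u_1)$, (14) and (17) give

$$\tfrac12\|u_1\|^2\ge\langle u_1v\rangle-\tfrac12\|v\|^2=\langle uv\rangle-\tfrac12\|v\|^2+O(\mathcal B^2),$$
$$\langle u_1,(L-1)u_1\rangle=-H+O(\mathcal B^2),\qquad \langle u_2g\rangle=\langle(u-v)g\rangle+O(\mathcal B\sqrt{\mathcal D}).$$

Together with (12), this yields

$$\begin{aligned}E(u)\ge{}&\big\langle W_1(u)+u\Gamma-\tfrac\beta2v^2-vg\big\rangle-\tfrac{\beta'}2H-\tfrac\delta2\langle g,\ell_\perp g\rangle\\&+\frac c\delta S-\eta Y-C(\mathcal B^2+\mathcal B\sqrt{\mathcal D}).\end{aligned} \tag{18}$$

**Step 3: the potential.** We have $|\Gamma(v)|\le CM$, and $M$ is large. So $\operatorname{sign}(s)(W_1'(s)+\Gamma(v))\ge\frac12|s|^3$ for $|s|\ge M$. This and $W_1''\ge-2$ give, pointwise,

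$$\begin{aligned}W_1(u)+u\Gamma&\ge W_1(\tilde u)+\tilde u\Gamma+\tfrac18(u^4-\tilde u^4)\\&\ge W_1(F)+F\Gamma+(W_1'(F)+\Gamma)w-w^2+\tfrac18(u^4-\tilde u^4).\end{aligned}$$

By (13) and (7), $|W_1'(F)+\Gamma|\le C(1+v^2)(|v|-a)_+\le CM|P|$. Insert these bounds in (18), and apply Proposition 5, (17) and Young's inequality. With $\Sigma=\mathcal D+S/\delta+Y_1$, we obtain

$$E(u)-e_*\ge c\Sigma-CM^2\mathcal B^2-\eta Y. \tag{19}$$

**Step 4: absorbing the errors.** Consider a point where $|\tilde u|>2$, and recall that $a\le1.2$ for small $\eta$. If $|v|\ge\frac34|\tilde u|$, then $P\ge v^2-a^2\ge c\tilde u^2$. Otherwise $|w|\ge\frac18|\tilde u|$, so $\tilde u^4\le64M^2w^2$. Hence
$$Y\le C\Sigma+CM^2\mathcal B^2 .$$
On the other hand, (16) gives
$$M^2\mathcal B^2\le3\eta\Lambda^4\Sigma+3Y/\log\Lambda .$$

As $\eta\to0$, these two inequalities imply $Y\le C\Sigma$ and $M^2\mathcal B^2=o(1)\Sigma$, uniformly in $u$ and $\mathbb T$. Now fix $\eta$ sufficiently small. Then (19) and (17) give

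$$E(u)-e_*\ge c\big(\mathcal D+Y+\|u-F(v)\|^2\big). \tag{20}$$

**Step 5: rigidity.** Now $M$ is bounded, and constants may depend on $R$. Let $\varrho(x)$ be the supremum over $B_R(x)$ of $|h|+|P|+|\nabla Q|+|Tp|+|TA|$. These functions and their derivatives have entries in $\mathcal I$. Sobolev's inequality on $B_R(x)$, averaged in $x$, gives $\langle\varrho^2\rangle\le C\mathcal D$.

Fix $x$ with $\varrho=\varrho(x)$ small. We have
$$a^2Q-Q^2=Tp\otimes p-vTA=O(\varrho),\qquad \operatorname{tr}Q=a^2+P-vh=a^2+O(\varrho).$$
So one eigenvalue of $Q(x)$ is $a^2+O(\varrho)$, and the others are $O(\varrho)$. Thus $Q=a^2\nu\otimes\nu+O(\varrho)$ throughout $B_R(x)$, for a fixed unit vector $\nu$.

The bounds on $Tp$ and $TA$ now give $p-(\nu\cdot p)\nu=O(\varrho)$ and $\Delta v-\partial_\nu^2v=O(\varrho)$ on this ball. Hence $y(t)=v(x+t\nu)$ satisfies $y''+y=O(\varrho)$ and $y'^2+y^2=a^2+O(\varrho)$. It follows that, for some $\varphi$,
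$$v(z)=a\cos(\nu\cdot z+\varphi)+O(\varrho)\qquad(z\in B_R(x)).$$
This also holds trivially when $\varrho$ is not small.

Since $F$ is Lipschitz, (13) gives $\langle\operatorname{dist}_R(u,\cdot)^2\rangle\le C(\mathcal D+\|u-F(v)\|^2)$. With (20), this proves (1).

If $E(u)=e_*$, then $u$ agrees with an element of $\mathcal S$ on every ball. The family $\mathcal S$ is compact for locally uniform convergence, so $u\in\mathcal S$. The converse was noted after Lemma 1. ∎

## 7. Proof of Theorem C

We return to the original length scale. Constants may now depend on $\delta$ and $\alpha$.

Let $b=2\pi/(k\sin\alpha)$ and $\mathcal Z=\mathbb R\times(\mathbb R/b\mathbb Z)$. A stripe in $\mathcal S$ is $b$-periodic in $y$ exactly when $\nu_2\in(\sin\alpha)\mathbb Z$. Since $\sin\alpha>\frac12$, these stripes form the families $\mathcal S_0$ and $\mathcal S_\pm$, with $\nu=(1,0)$ and $\nu=(\cos\alpha,\pm\sin\alpha)$ respectively. For $\alpha=\pi/2$ the last two families coincide.

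**The functional.** Let $\mathcal X$ consist of those $u\in H^2_{\rm loc}(\mathcal Z)$ that agree with an element of $\mathcal S_0$ for $x\ll0$ and with an element of $\mathcal S_+$ for $x\gg0$. Fix $\rho\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put

$$\mathcal L(u)=\frac1{2\delta}|(1+\Delta)u|^2+W_0(u)-e_*,\qquad J(u)=\lim_{n\to\infty}\int_{\mathcal Z}\rho(x/n)\,\mathcal L(u).$$

For a stripe, $\int\mathcal L\,dy$ is periodic in $x$ with mean zero. So the limit exists, and $|J(u)-\int_{|x|<n}\mathcal L(u)|\le C$ for all large $n$, with $C$ independent of $u$.

Join the ends $x=\pm n$ by interpolating between the two stripes across a band of width one. This gives a function on a torus, at bounded extra cost. By (1),

$$\int_{\mathcal Z}\big(\operatorname{dist}_R(u,\cdot)^2+u^4\mathbf 1_{|u|>2}\big)\le C_R\,(J(u)+C). \tag{21}$$

Hence $\inf_{\mathcal X}J$ is finite. Let $(u_n)$ be a minimizing sequence, and put $\Omega_j=(j,j+2)\times(\mathbb R/b\mathbb Z)$ for $j\in\mathbb Z$.

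**Local compactness.** By (21), $u_n$ is bounded in $L^4(\Omega_j)$, uniformly in $n$ and $j$. For $\phi\in C_c^\infty(\Omega_j)$ with $\|\phi\|_{H^2}\le1$, and for $|t|\le1$,

$$-o(1)\le J(u_n+t\phi)-J(u_n)=t\int\big(\delta^{-1}(1+\Delta)u_n\,(1+\Delta)\phi+W_0'(u_n)\phi\big)+O(t^2).$$

Thus $\delta^{-1}(1+\Delta)^2u_n+W_0'(u_n)\to0$ in $H^{-2}(\Omega_j)$, uniformly in $j$. Since $W_0'(u_n)$ is bounded in $L^{4/3}(\Omega_j)\subset H^{-2}(\Omega_j)$, interior elliptic estimates give uniform local $H^2$ bounds. Every sequence of translates of the $u_n$ therefore has a subsequence converging locally uniformly to a bounded solution, which is smooth by elliptic regularity.

**Concentration.** Call $j$ *$\epsilon$-bad* if the $L^2(\Omega_j)$ distance from $u_n$ to $\mathcal S_0\cup\mathcal S_+\cup\mathcal S_-$ exceeds $\epsilon$. Fix $R$ large. A stripe that is $b$-periodic in $y$ on a large disc is so everywhere. By compactness of $\mathcal S$, there is therefore $\epsilon'>0$ such that $\operatorname{dist}_R(u_n,\cdot)\ge\epsilon'$ on $\Omega_j$ whenever $j$ is $\epsilon$-bad. By (21), the number of $\epsilon$-bad indices is bounded uniformly in $n$, for every $\epsilon>0$.

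Distinct families lie at positive $L^2$ distance on a band of width one. Fix $\epsilon_0$ smaller than a third of these distances. Each index that is not $\epsilon_0$-bad has a *type*, namely the family to which $u_n$ is close there. Adjacent such indices have the same type, because their cells overlap.

As in [BHI], pass to a subsequence along which the $\epsilon_0$-bad indices form a fixed number of clusters, with bounded diameters and mutual distances tending to infinity. We may assume the types between clusters are fixed. The type is $\mathcal S_0$ before the first cluster and $\mathcal S_+$ after the last. So some cluster has type $\mathcal S_0$ on its left and one of the types $\mathcal S_\pm$ on its right.

Translate this cluster to the origin and pass to the limit. The limit is a solution with these types at its two ends, and it has finitely many $\epsilon$-bad indices for every $\epsilon>0$. Its distance to the corresponding family therefore tends to zero at each end. Reflecting in $y$ if necessary proves the theorem. ∎
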